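\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Fb}{\bar F}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}
\title{The exact tail condition for linear growth in last-passage
percolation, and fluctuations under heavy tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which i.i.d.\ nonnegative weights on $\ZZ^d$, $d\ge2$, give
linear growth in directed last-passage percolation, and for greedy lattice
paths and animals. In all three models the necessary and sufficient
condition is
$$\int_0^\infty x^{(d-1)/(d+1)}P(W>x)^{2/(d+1)}\,dx<\infty .$$
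This closes the gap left by Cox, Gandolfi, Griffin and Kesten and by Martin.
We also find the order of the expected optimum for every weight law and
every system size. For tails $x^{-2}$ in the plane it is $n(\log n)^{3/4}$.
The same method gives the exact order of the fluctuations of the Poisson
last-passage model with tails $x^{-\alpha}$, $d<\alpha<(3d+1)/2$.
In the plane the exponents are $3/(2\alpha-1)$ and
$(\alpha+1)/(2\alpha-1)$, as predicted by Zhang and Krug. The prediction
extends to $\alpha<5$, while our proof stops at $\alpha=7/2$.
\end{abstract}

\section{Introduction and results}

We consider three maximization problems in a random environment on $\ZZ^d$,
$d\ge2$. Let $\{W_v:v\in\ZZ^d\}$ be independent copies of a nonnegative
random variable $W$, and put $\Fb(x)=P(W>x)$. The weight of a finite set of
sites is the sum of the $W_v$ over the set. Write $\one=(1,\dots,1)$, and
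let
\begin{itemize}
\item $H_n$ be the largest weight of a path from $0$ to $(n-1)\one$ whose
steps are positive coordinate vectors,
\item $M_n$ be the largest weight of a self-avoiding path of $n$ sites that
starts at $0$,
\item $N_n$ be the largest weight of an animal of size $n$, that is, a
connected set of $n$ sites that contains $0$.
\end{itemize}
Then $H_n\le M_{dn}\le N_{dn}$. In the plane $H_n$ is the last-passage time
of the corner growth model, which encodes the totally asymmetric exclusion
process with waiting times distributed as $W$.

The first question is when these quantities grow linearly in $n$. The
following was known.

(i) Cox, Gandolfi, Griffin and Kesten \cite{cggk} and Gandolfi and Kesten
\cite{gk} proved that $M_n/n$ and $N_n/n$ converge to finite constants,
a.s.\ and in $L^1$, if $E[W^d(\log^+W)^{d+a}]<\infty$ for some $a>0$.
Martin \cite{ma1,ma2} weakened the hypothesis to
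$\int_0^\infty\Fb(x)^{1/d}dx<\infty$, and also treated the directed model.

(ii) A single large weight shows that $EW^d<\infty$ is necessary. Ganguly,
Ginsburg and Nam \cite{ggn} showed that this moment condition is not
sufficient. For $\Fb(x)\sim x^{-2}$ in the plane they bounded $H_n$ below
by $n(\log n)^{3/4}$, up to a factor $\log\log n$, against an upper bound
of order $n\log n$. They have analogous results in higher dimensions.

As far as we know, no condition that is both necessary and sufficient has
been found. Ours is expressed by the Lorentz quasi-norm
\begin{equation}
\|W\|_*=\left(\int_0^\infty x^{r-1}\Fb(x)^{2/(d+1)}dx\right)^{1/r},
\qquad r=\frac{2d}{d+1}.
\label{norm}
\end{equation}
Note that $\|cW\|_*=c\|W\|_*$. If $\Fb(x)\asymp x^{-d}(\log x)^{-a}$, then
$EW^d<\infty$ means $a>1$, Martin's condition means $a>d$, and
$\|W\|_*<\infty$ means $a>(d+1)/2$.

The second question concerns fluctuations when $\Fb(x)\asymp x^{-\alpha}$.
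For $\alpha<2$ in the plane, growth is superlinear and Hambly and Martin
\cite{hm} found the scaling limit. For $\alpha>d$, a scaling argument of
Zhang \cite{zh} and Krug \cite{kr}, taken up in \cite{bbp}, predicts
longitudinal and transversal exponents
\begin{equation}
\chi=\frac{d+1}{2\alpha-d+1},\qquad
\xi=\frac{1+\chi}2=\frac{\alpha+1}{2\alpha-d+1}.
\label{exps}
\end{equation}
These should hold as long as $\chi$ exceeds its light-tailed value, which
in the plane means $2<\alpha<5$. Results of this type exist for polymers
whose temperature grows with $n$ \cite{al,dz,bt}. We know of no proof of
(\ref{exps}) for a last-passage model with $\alpha>d$.

We treat this question in the Poisson version of the model \cite{cp}. Give
the points of a rate 1 Poisson process on $\RR^d$ independent weights
distributed as $W$. Write $x<y$ if $x_i<y_i$ for all $i$. Let $T(x,y)$ be
the largest weight of a chain $x<z_1<\dots<z_j<y$ of Poisson points, and
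put $T(t)=T(0,t\one)$. Let $\Delta(t)$ be the largest distance from the
diagonal of a point that belongs to an optimal chain for $T(t)$.

Our method comes from Sepp\"al\"ainen's bound on the fluctuations of a
second class particle \cite{se}. That argument has three parts. (i) A
variational formula reduces the problem to a comparison of candidate
maximizers on a mesh. (ii) Each candidate obeys an upper tail bound that is
valid at every size. (iii) The macroscopic problem penalizes a displacement
quadratically, and this penalty pays for the sum over the candidates.

We run this argument once for each dyadic size of the weights. The mesh is
the set of sites that carry a weight of size $2^k$, and the tail bound
concerns the weights below that size. The outcome is a tail bound of the
same form that includes the weights of size $2^k$, so the step can be
iterated. The quadratic penalty is the source of the power $2/(d+1)$ in
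(\ref{norm}).

Several other ideas are borrowed. The lower bound in Section \ref{secproof}
bends a path through selected points, scale by scale, as in \cite{ls,ggn}.
Concentration is obtained by the entropy method, which was applied to
passage times in \cite{dhs}. Lemma \ref{meanlm} combines Alexander's
approach to convergence rates \cite{ale} with the device of extending a
path past its endpoints from \cite{bss}. Deducing transversal bounds from
curvature goes back to \cite{np}.

Here are the results. For $0<u\le1$ let
$Q(u)=\sup\{x\ge0:\Fb(x)\ge u\}$, with $\sup\emptyset=0$, and put
$q_n=Q(n^{-d})$.

\begin{thm}\label{thm1}
If $\|W\|_*<\infty$, then $H_n/n$, $M_n/n$ and $N_n/n$ converge a.s.\ and
in $L^1$ to constants. These constants lie between $c\|W\|_*$ and
$C\|W\|_*$, where $0<c<C<\infty$ depend only on $d$. If $\|W\|_*=\infty$,
then all three ratios tend to infinity a.s.
\end{thm}

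\begin{thm}\label{thm2}
Put $\Phi_n=n\|W\wedge q_n\|_*+n^dE(W-q_n)^+$. There are constants
$0<c<C<\infty$, depending only on $d$, such that for every law of $W$ and
every $n\ge1$,
$$c\,\Phi_n\le EH_n\le EM_{dn}\le EN_{dn}\le C\,\Phi_n .$$
In particular, if $\Fb(x)\asymp x^{-d}$, these means are of order
$n(\log n)^{(d+1)/(2d)}$.
\end{thm}

\begin{thm}\label{thm3}
Suppose $x^\alpha\Fb(x)$ is bounded above and bounded away from zero on
$[1,\infty)$, where $d<\alpha<(3d+1)/2$. Define $\chi$ and $\xi$ by
{\rm(\ref{exps})}. Then $\mu=\lim_{t\to\infty}ET(t)/t$ is finite and
positive, and there are $0<c<C<\infty$ such that for all $t,s\ge1$,
\begin{equation}
E|T(t)-\mu t|\le Ct^\chi,\qquad P\{\Delta(t)\ge st^\xi\}\le Cs^{-2}.
\label{upper3}
\end{equation}
Moreover, for each $s\ge1$ and all large enough $t$,
\begin{equation}
P\{T(t)\ge\mu t+st^\chi,\ \Delta(t)\ge s^{1/2}t^\xi\}
\ge cs^{-\alpha+(d-1)/2}.
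\label{lower3}
\end{equation}
\end{thm}

Thus $(T(t)-\mu t)/t^\chi$ is tight, and each of its limit laws has an
upper tail that is at least polynomial. No limit law is degenerate,
Gaussian or Tracy--Widom.

Theorems \ref{thm1} and \ref{thm2} answer the first question completely.
Theorem \ref{thm3} answers only part of the second. It covers the range
$\chi>1/2$, it does not prove convergence in law, and it does not cover
the lattice, where the curvature of the limit shape is unknown.

We begin with the macroscopic estimates, then set up the variational
decomposition, and then combine the two into exponential bounds. The last
two sections prove the theorems. Constants $c,C$ may change from line to
line. They depend only on $d$, except in the arguments for Theorem
\ref{thm3}, where they may also depend on the law of $W$.

\section{Properties of the macroscopic costs}

Throughout, $|\cdot|$ is the Euclidean norm.

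\begin{lm}\label{euclid}
There is a constant $C_1\ge1$ such that for all $\la,\delta\in(0,1]$ and
all unit vectors $\omega$,
$$\sum_{u\in\ZZ^d}\exp\{-\la(\delta|u|+|u|-u\cdot\omega)\}
\le C_1\la^{-d}\delta^{-(d+1)/2}.$$
\end{lm}

{\it Proof.} The exponent is a $3$-Lipschitz function of $u$, so the sum is
at most a constant times the integral over $\RR^d$. Use polar coordinates,
with $\phi$ the angle between $u$ and $\omega$. Since
$1-\cos\phi\ge\phi^2/5$ on $[0,\pi]$, the integral is at most
$$C\la^{-d}\int_0^\infty\frac{\phi^{d-2}\,d\phi}{(\delta+\phi^2/5)^d}
=C'\la^{-d}\delta^{-(d+1)/2}.$$
\qed

In the directed problem the geometric mean takes the place of the norm. Put
$$A(u)=\frac1d\sum_iu_i,\qquad u^\perp=u-A(u)\one,\qquad
G(u)=\Bigl(\prod_iu_i\Bigr)^{1/d},$$
the last for $u\in\RR_+^d$. The distance from $u$ to the diagonal is
$|u^\perp|$.

\begin{lm}\label{amgm}
For nonzero $u\in\RR^d_+$,
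\begin{equation}
c\,\frac{|u^\perp|^2}{A(u)}\le A(u)-G(u)\le C\,\frac{|u^\perp|^2}{A(u)}.
\label{curv}
\end{equation}
For all $\la,\delta,m>0$,
\begin{equation}
\int_{\RR_+^d}e^{-\la[\delta A(u)+m(A(u)-G(u))]}du
\le C\la^{-d}m^{-(d-1)/2}\delta^{-(d+1)/2}.
\label{curvint}
\end{equation}
\end{lm}

{\it Proof.} By homogeneity it suffices to prove (\ref{curv}) on the
compact simplex $\{A=1\}$. There $1-G$ is continuous, vanishes only at
$\one$, and equals $|u^\perp|^2/(2d)+O(|u^\perp|^3)$. This gives
(\ref{curv}). Integrate (\ref{curvint}) along rays first. By (\ref{curv})
the result is at most
$C\la^{-d}\int_{\RR^{d-1}}(\delta+cm|y|^2)^{-d}dy$, which has the stated
form. \qed

\section{The variational decomposition}

A weight is of class $0$ if it is at most $1$, and of class $k\ge1$ if it
lies in $(2^{k-1},2^k]$. Let $p_k$ be the probability that $W$ is of class
$k$.

We start with the lattice. Put $W_v^k=W_v\,1\{1<W_v\le2^k\}$. For a finite
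set $B\subset\ZZ^d$, let $\ell(x,B,y)$ be the length of the shortest
polygonal line from $x$ to $y$ that visits every site of $B$. Define
$$S_k(x,y)=\sup_B\Bigl\{\sum_{v\in B}W_v^k-2\ell(x,B,y)\Bigr\},
\qquad x,y\in\ZZ^d .$$
Then $S_k$ is nondecreasing in $k$, and $S_0(x,y)=-2|x-y|$. A walk around a
spanning tree shows that $\ell(0,B,0)\le2n$ for every animal $B$ of size
$n$. Hence
\begin{equation}
\sum_{v\in B}W_v\,1\{W_v\le2^k\}\le5n+S_k(0,0).
\label{animal}
\end{equation}

We will cut a polygonal line into pieces that collect disjoint sets of
sites. The following form of the van den Berg--Kesten inequality \cite{bk}
separates the pieces.

\begin{lm}\label{bklm}
Let $\{Y_v\}$ be independent nonnegative variables, and let $c_0,\dots,c_j$
be deterministic real functions of a finite set of sites. Put
$Y_i(B)=\sum_{v\in B}Y_v-c_i(B)$. Then for $\la>0$,
$$E\exp\Bigl\{\la\sup\sum_{i=0}^jY_i(B_i)\Bigr\}
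\le\prod_{i=0}^jE\exp\Bigl\{\la\sup_BY_i(B)\Bigr\},$$
where the first supremum is over pairwise disjoint finite sets
$B_0,\dots,B_j$.
\end{lm}

{\it Proof.} By monotone convergence we may work in a finite set of sites.
Take independent copies $Y^0,\dots,Y^j$ of the field. One site $v$ at a
time, let $B_i$ collect $Y^i_v$ in place of $Y_v$, keeping the sets
disjoint. Condition on the variables at all other sites. Before the change
the supremum has the form $\max\{b,\max_ib_i+Y_v\}$. Afterwards it is
$\max\{b,\max_i(b_i+Y_v^i)\}$. If $i^*$ maximizes $b_i$, the latter is at
least $\max\{b,b_{i^*}+Y_v^{i^*}\}$, which has the law of the former. So
each change increases the supremum stochastically. After the last change,
drop the disjointness constraint. \qed

\begin{lm}\label{decomp}
Let $k\ge1$ and $\la=2^{-k}$. With $z_0=x$ and $z_{j+1}=y$,
\begin{equation}
Ee^{\la S_k(x,y)}\le\sum_{j\ge0}(ep_k)^j\sum_{z_1,\dots,z_j\in\ZZ^d}\
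\prod_{i=0}^jEe^{\la S_{k-1}(z_i,z_{i+1})}.
\label{dec}
\end{equation}
The terms with $j\ge1$ alone bound
$E[e^{\la S_k(x,y)};S_k(x,y)>S_{k-1}(x,y)]$.
\end{lm}

{\it Proof.} Given $B$, list its sites of class $k$ as $z_1,\dots,z_j$, in
the order in which a shortest line visits them. They split the rest of $B$
into disjoint sets $B_0,\dots,B_j$, and
$$\sum_{v\in B}W_v^k-2\ell(x,B,y)\le j2^k+
\sum_{i=0}^j\Bigl\{\sum_{v\in B_i}W^{k-1}_v-2\ell(z_i,B_i,z_{i+1})\Bigr\}.$$
Let $\Sigma(z)$ be the supremum of the last sum over disjoint sets that
avoid $z_1,\dots,z_j$. Then
$$e^{\la S_k(x,y)}\le\sum_{j\ge0}e^j\sum_{z_1,\dots,z_j\ \rm distinct}
1\{z_1,\dots,z_j\mbox{ are of class }k\}\,e^{\la\Sigma(z)}.$$
The indicator is independent of $\Sigma(z)$. Take expectations and apply
Lemma \ref{bklm}, with $Y_v=W_v^{k-1}$ away from $z_1,\dots,z_j$ and
$Y_v=0$ at those sites. On the event $S_k>S_{k-1}$, the sets $B$ with $j=0$
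can be left out of the supremum. \qed

Now we turn to the Poisson setting. Let $X$ be a Poisson process on $\RR^d$
of constant intensity at most 1, with i.i.d.\ weights in $[0,w]$. Let $T_X$
denote its passage times. Translations and volume-preserving diagonal maps
preserve the law of $X$ and the order. Therefore
\begin{equation}
T_X(x,y)\mbox{ has the law of }T_X(G(y-x)).
\label{boost}
\end{equation}
The same holds for $T$. For $\la>0$ define
$$\Lambda_X(\la,t)=\la^{-1}\log Ee^{\la T_X(t)}.$$
This function is nondecreasing in both arguments and is at least $ET_X(t)$.
It is superadditive in $t$, because disjoint boxes are independent. Hence
$$m_X(\la):=\sup_{t>0}\frac{\Lambda_X(\la,t)}t
=\lim_{t\to\infty}\frac{\Lambda_X(\la,t)}t,$$
and we have a bound that is valid for boxes of every size and shape:
\begin{equation}
Ee^{\la T_X(x,y)}\le e^{\la m_X(\la)G(y-x)}.
\label{allsize}
\end{equation}
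The expected number of chains of $j$ points in $(0,t)^d$ is at most
$t^{dj}/(j!)^d$. Consequently $m_X(\la)\le\la^{-1}de^{\la w/d}<\infty$.

\section{Exponential bounds}

\begin{prop}\label{latprop}
There is $\e_0>0$, depending only on $d$, with the following property. If
$\|W\|_*\le\e_0$, then $2^{kd}p_k\le1$ and
$Ee^{2^{-k}S_k(0,0)}\le4$ for all $k\ge0$, and $\sup_kS_k(0,0)<\infty$ a.s.
\end{prop}

{\it Proof.} For $k\ge1$ put $\delta_k=(4eC_12^{kd}p_k)^{2/(d+1)}$. Since
$p_k\le\Fb(x)$ for $2^{k-2}\le x\le2^{k-1}$, we have
$\sum_k\delta_k\le C\|W\|_*^r$. Choose $\e_0$ so that $\sum_k\delta_k\le1$.
Then $2^{kd}p_k\le\delta_k\le1$ for $k\ge1$. Put
$\tau_k=2-\delta_1-\dots-\delta_k\ge1$. We prove by induction that
\begin{equation}
Ee^{2^{-k}S_k(x,y)}\le4e^{-2^{-k}\tau_k|x-y|}\qquad\mbox{for all }x,y.
\label{mass}
\end{equation}
This is clear for $k=0$. Assume it for $k-1$ and put $\la=2^{-k}$. The
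parameter has been halved, so the Cauchy--Schwarz inequality gives
\begin{equation}
Ee^{\la S_{k-1}(z,z')}\le2e^{-\la\tau_{k-1}|z'-z|}.
\label{half}
\end{equation}
If $p_k=0$ we are done. Otherwise choose a unit vector $\omega$ with
$(y-x)\cdot\omega=|y-x|$. Since $\tau_k\ge1$,
$$e^{-\la\tau_{k-1}|u|}\le e^{-\la\tau_ku\cdot\omega}\psi(u),\qquad
\psi(u)=e^{-\la(\delta_k|u|+|u|-u\cdot\omega)}\le1 .$$
Insert these bounds in (\ref{dec}), with $u=z_{i+1}-z_i$. The linear terms
telescope. Bound the last factor $\psi$ by 1 and sum over the other
increments:
$$Ee^{\la S_k(x,y)}\le2e^{-\la\tau_k|x-y|}
\sum_{j\ge0}\Bigl(2ep_k\sum_u\psi(u)\Bigr)^j .$$
By Lemma \ref{euclid} and the choice of $\delta_k$, the ratio of this
series is at most $1/2$. This proves (\ref{mass}).

Next, $S_k(0,0)\ge0$. So the last statement of Lemma \ref{decomp} and
(\ref{half}) give
$$P\{S_k(0,0)>S_{k-1}(0,0)\}
\le2\sum_{j\ge1}\Bigl(2ep_k\sum_ue^{-\la|u|}\Bigr)^j
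\le2\sum_{j\ge1}(C2^{kd}p_k)^j .$$
After decreasing $\e_0$, this is at most $C'2^{kd}p_k\le C'\delta_k$, which
is summable. By the Borel--Cantelli lemma, the finite sequence of values
$S_k(0,0)$ is eventually constant. \qed

The rest of this section is needed only for Theorem \ref{thm3}, and we
assume its hypotheses. After dividing the weights by a constant, we may
also assume that $P(0<W\le1)>0$. Put
$$\gamma=\frac{2(\alpha-d)}{d+1}\in(0,1),\qquad\mbox{so that}\qquad
\chi(1+\gamma)=1 .$$
Let $T_k$, $\Lambda_k$ and $m_k$ refer to the Poisson points of classes
$0,\dots,k$. Put
$$f_k(t)=ET_k(t),\qquad
\mu_k=\sup_tf_k(t)/t=\lim_{t\to\infty}f_k(t)/t .$$
Then $\mu_0>0$. By monotone convergence $\mu=\sup_tET(t)/t=\sup_k\mu_k$.

\begin{lm}\label{layer}
Let $X'$ be obtained from $X$ by adding an independent Poisson process of
intensity $p$ with weights at most $1/\la$. If $m_X(\la)\ge\mu_0$, then
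$$m_{X'}(\la)\le m_X(\la)+C(p\la^{-d})^{2/(d+1)}.$$
\end{lm}

{\it Proof.} Put $m=m_X(\la)$. Cut a chain at its added points
$z_1<\dots<z_j$, and put $z_0=0$, $z_{j+1}=t\one$. The boxes between
consecutive points are disjoint. By the Mecke formula and (\ref{allsize}),
$$Ee^{\la T_{X'}(t)}\le\sum_{j\ge0}(ep)^j\int_{z_0<\dots<z_{j+1}}\
\prod_{i=0}^je^{\la mG(z_{i+1}-z_i)}\,dz_1\cdots dz_j .$$
Write $e^{\la mG(u)}=e^{\la(m+\delta)A(u)}\psi(u)$, where $\psi\le1$ is the
integrand in (\ref{curvint}). The terms $A(z_{i+1}-z_i)$ add up to $t$, so
the right side is at most $e^{\la(m+\delta)t}\sum_j(ep\int\psi)^j$. By
(\ref{curvint}) the series is at most 2 when
$\delta=C(p\la^{-d})^{2/(d+1)}$ with $C$ large. Let $t\to\infty$. \qed

We also use Wu's modified logarithmic Sobolev inequality \cite{wu}, written
with the help of the Mecke formula. Let $\Pi$ be a Poisson process of
finite total intensity. Let $F$ be an increasing functional with
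$0\le F\le C|\Pi|$. Then
\begin{equation}
E[Fe^F]-Ee^F\log Ee^F\le
\frac12E\Bigl[e^F\sum_{z\in\Pi}\bigl(F(\Pi)-F(\Pi\setminus z)\bigr)^2\Bigr].
\label{lsi}
\end{equation}
(Wu's inequality has $e^{-x}+x-1$ in place of $x^2/2$, which is smaller for
$x\ge0$.)

\begin{prop}\label{poiprop}
Put $\e=(1-2^{\gamma-1})/2<1/4$ and $\la_k=\e2^{-k}$. For all $k\ge0$ and
$t>0$,
\begin{align}
&m_k(\la_k)\le\mu_k+C2^{-k\gamma},\qquad \mu\le\mu_k+C2^{-k\gamma},
\label{ab}\\
&\Lambda_k(\la_k,t)\le f_k(t)+Ct2^{-k\gamma}+\tfrac14(\mu_kt-f_k(t)).
\label{cc}
\end{align}
\end{prop}

{\it Proof.} Put $\rho_k=m_k(\la_k)-\mu_k\ge0$ and $\rho_{-1}=0$. For
$0\le j\le k$, let $T_{k,j}$, $\Lambda_{k,j}$ and $m_{k,j}$ refer to the
points of classes $0,\dots,k$ with the weights of class $j$ doubled.

Since $p_i\le C2^{-i\alpha}$, Lemma \ref{layer} shows that adding class $i$
at parameter $\la_i$ raises $m$ by at most $C2^{-i\gamma}$. This holds
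whether or not that class is doubled. Lowering the parameter does not raise
$m$. For $j\ge1$, start from the classes below $j$ and add the classes
$j,\dots,k$ in turn. For $j=0$, start from the doubled class 0. In both
cases we get
\begin{equation}
m_{k,j}(\la_k)\le\mu_k+\rho_{j-1}+C_22^{-j\gamma},
\label{doubled}
\end{equation}
with $C_2$ independent of $j$ and $k$.

Fix $t$, and let $E_\la$ be expectation under the law tilted by
$e^{\la T_k(t)}$. Choose an optimal chain for $T_k(t)$, and let $Y_j$ be
the total weight of its points of class $j$. Deleting a point changes
$T_k(t)$ only if the point is on this chain, and then by at most its
weight. So (\ref{lsi}), applied to $F=\la T_k(t)$, gives
$$\frac{\partial}{\partial\la}\Lambda_k(\la,t)
\le\frac12\sum_{j=0}^k2^jE_\la Y_j .$$
Now $Y_j\le T_{k,j}(t)-T_k(t)$. By Jensen's inequality under $E_\la$, for
$\la\le\la_k$,
$$E_\la Y_j\le\Lambda_{k,j}(\la,t)-\Lambda_k(\la,t)
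\le m_{k,j}(\la_k)\,t-f_k(t).$$
Integrate over $0<\la\le\la_k$ and use (\ref{doubled}):
\begin{equation}
\Lambda_k(\la_k,t)-f_k(t)\le\frac{\e t}2\sum_{j=0}^k2^{j-k}
(\rho_{j-1}+C_22^{-j\gamma})+\e(\mu_kt-f_k(t)).
\label{herbst}
\end{equation}
Divide by $t$ and let $t\to\infty$. The last term disappears, and by the
choice of $\e$,
$$2^{k\gamma}\rho_k\le\frac\e2\sum_{j=0}^k2^{(j-k)(1-\gamma)}
(2^{j\gamma}\rho_{j-1}+C_2)
\le\frac12\max_{j<k}2^{j\gamma}\rho_j+\frac{C_2}4 .$$
By induction $\rho_k\le C_22^{-k\gamma}$, which is the first part of
(\ref{ab}). Substituting this in (\ref{herbst}) gives (\ref{cc}). Finally,
adding the classes $k+1,\dots,l$ gives
$\mu_l\le m_l(\la_l)\le m_k(\la_k)+C2^{-k\gamma}$. Let $l\to\infty$. \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}
\label{secproof}

We first show that
\begin{equation}
EN_n\le Cn\|W\|_*,\qquad
\limsup_{n\to\infty}N_n/n\le C\|W\|_*\quad\mbox{a.s.}
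\label{up}
\end{equation}
By scaling we may assume $\|W\|_*=\e_0$. Letting $k\to\infty$ in
(\ref{animal}) gives $N_n\le5n+\sup_kS_k(0,0)$. So the second bound follows
from Proposition \ref{latprop}. For the first, take $k$ with
$n\le2^k<2n$. Jensen's inequality gives $ES_k(0,0)\le2^k\log4$. The
weights above $2^k$ in $[-n,n]^d$ have expected sum at most
$$(2n+1)^d\sum_{i>k}2^ip_i\le Cn^d2^{-k(d-1)}\le Cn .$$
Together with (\ref{animal}), this proves (\ref{up}).

The upper bound of Theorem \ref{thm2} follows at once. Apply (\ref{up}) to
the weights $W_v\wedge q_n$, and add up $(W_v-q_n)^+$ over all of
$[-dn,dn]^d$.

For the lower bound, put $w_k=Q(8^{-kd})$ and $a_k=8^{-k}w_k$.

\begin{lm}\label{lowlm}
There are $\kappa\in(0,1)$ and $c>0$, depending only on $d$, such that
$$EH_n\ge cn\Bigl(\sum_{k=0}^Ka_k^r\Bigr)^{1/r}
\qquad\mbox{whenever }K\ge0\mbox{ and }8^K\le\kappa n .$$
\end{lm}

{\it Proof.} Give each point of a rate 1 Poisson process an independent
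uniform label $\zeta\in(0,1)$ and the weight $Q(\zeta)$. This weight has
the law of $W$. The point is of level $k$ if
$8^{-(k+1)d}<\zeta\le8^{-kd}$. The levels are independent Poisson
processes. Level $k$ has intensity at least $8^{-kd}/2$ and weights at
least $w_k$.

Call a chain $x=z_0<z_1<\dots<z_{j+1}=y$ sparse if $G(z_{i+1}-z_i)>1$ for
$0\le i\le j$. Only $z_1,\dots,z_j$ are Poisson points, and only they carry
weight. For $s>1$, let $F_k(s)$ be the expected largest weight of a sparse
chain from $0$ to $s\one$ that uses the levels $0,\dots,k$. Put $F_{-1}=0$.
Each $F_k$ is superadditive. The maps behind (\ref{boost}) preserve
sparseness, so the corresponding mean from $x$ to $y$ is $F_k(G(y-x))$.

The points of a sparse chain lie in distinct cells $v+[0,1)^d$, and the
sites $v$ lie on a directed lattice path. The largest weight in a cell
exceeds $x$ with probability $1-e^{-\Fb(x)}\le\Fb(x)$. Hence
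$EH_n\ge F_K(n)$.

Let $a=(\sum_{k\le K}a_k^r)^{1/r}$, which we may assume positive. Put
$\beta_j=(a_j/a)^{r/2}$ for $j<K$, and $\beta_K=1$. For $0\le k\le K$ and a
constant $\kappa<1/16$ to be chosen, define
$$\sigma_k=\kappa\max_{0\le j\le K}2^{-|j-k|}\beta_j,\qquad
t_k=8^k\sigma_k^{-(d-1)/d}.$$
Then $0<\sigma_k\le\kappa=\sigma_K$, $\sigma_k\le2\sigma_{k-1}$, and
$\sum_k\sigma_k^2\le4\kappa^2$. It follows that
$$t_0>4,\qquad t_k\ge4t_{k-1},\qquad t_K\le8^K/\kappa\le n .$$

We claim that $F_k(s)\ge\nu_ks$ for $s\ge t_k$, where $\nu_{-1}=0$ and
$$\nu_k=(1-C_3\sigma_k^2)\nu_{k-1}+c_0a_k\sigma_k^{(d-1)/d}.$$
Here $C_3$ and $c_0>0$ depend only on $d$, and we choose $\kappa$ so that
$4C_3\kappa^2\le1/2$. By superadditivity it suffices to treat
$t_k\le s\le2t_k$. The region
$$\{z:\ s/3\le A(z)\le2s/3,\ |z^\perp|\le\sigma_ks\}$$
has volume at least $c\sigma_k^{d-1}t_k^d=c8^{kd}$. So it contains a point
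of level $k$ with probability at least some $2c_0>0$.

If it does, choose such a point $z$, looking at level $k$ only. All
coordinates of $z$ and of $s\one-z$ are at least $s/4$. This number exceeds
1, and for $k\ge1$ it is at least $t_{k-1}$. By (\ref{curv}),
$$G(z)+G(s\one-z)\ge(1-C_3\sigma_k^2)s .$$
Join $0$ to $z$ and $z$ to $s\one$ by optimal sparse chains in the lower
levels. By induction, the resulting sparse chain has conditional mean
weight at least $w_k+(1-C_3\sigma_k^2)\nu_{k-1}s$. If the region contains
no point of level $k$, use the lower levels alone, which yield at least
$\nu_{k-1}s$. Since $w_k/s\ge a_k\sigma_k^{(d-1)/d}/2$, the claim follows.

The product of the factors $1-C_3\sigma_k^2$ is at least $1/2$. Also
$\sigma_k\ge\kappa(a_k/a)^{r/2}$ and $r(d-1)/(2d)=r-1$. Therefore
$$\nu_K\ge\frac{c_0\kappa}2\sum_{k=0}^Ka_k(a_k/a)^{r-1}
=\frac{c_0\kappa}2\,a .$$
\qed

Every site of $\{0,\dots,n-1\}^d$ lies on an admissible path, so $H_n$ is
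at least the largest of $n^d$ weights. Thus
\begin{equation}
EH_n\ge\frac12\int_0^\infty\min\{1,n^d\Fb(x)\}\,dx
=\frac12\bigl(q_n+n^dE(W-q_n)^+\bigr).
\label{maxw}
\end{equation}
If $\kappa n<1$, then $n\|W\wedge q_n\|_*\le q_n/\kappa$, and (\ref{maxw})
suffices. Otherwise let $K$ be the largest integer with $8^K\le\kappa n$.
For $x>w_k$ we have $\Fb(x)^{2/(d+1)}\le8^{-kr}$. Split the integral
(\ref{norm}) at $w_0,\dots,w_K$ to get
$$\|W\wedge q_n\|_*^r\le8^r\sum_{k=0}^Ka_k^r+(8^{-K}q_n)^r .$$
Since $8^{-K}<8/(\kappa n)$, Lemma \ref{lowlm} and (\ref{maxw}) give
$EH_n\ge c\,\Phi_n$. If $\Fb(x)\asymp x^{-d}$, then $q_n\asymp n$,
$\|W\wedge q_n\|_*^r\asymp\log n$ and $n^dE(W-q_n)^+\asymp n$. This
completes the proof of Theorem \ref{thm2}.

We turn to Theorem \ref{thm1}. For bounded weights the three ratios
converge a.s.\ and in $L^1$ to constants. This follows from Kingman's
theorem for $H_n$, and from \cite{gk} for $M_n$ and $N_n$.

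Suppose $\|W\|_*<\infty$. Replacing $W$ by $W\wedge b$ lowers each of
$H_n$, $M_n$, $N_n$ by at most the value of $N_{dn}$ for the weights
$(W_v-b)^+$. By dominated convergence, $\|(W-b)^+\|_*\to0$ as $b\to\infty$.
So (\ref{up}) transfers both modes of convergence to $W$, and it bounds the
limits by $C\|W\|_*$. The lower bound comes from Theorem \ref{thm2},
because $\|W\wedge q_n\|_*\to\|W\|_*$.

If $\|W\|_*=\infty$, the case just proved shows that the lower limits of
the three ratios are a.s.\ at least $c\|W\wedge b\|_*$ for every $b$. Let
$b\to\infty$. \qed

\section{Proof of Theorem \ref{thm3}}

By (\ref{ab}), $0<\mu_0\le\mu<\infty$. Put
$k(t)=\max\{0,\lceil\chi\log_2t\rceil\}$ and $h=t^\xi$. For $t\ge1$,
$$t^\chi\le2^{k(t)}\le2t^\chi,\qquad t2^{-k(t)\gamma}\le t^\chi,\qquad
h^2/t=t^\chi .$$
Define $g(t)=\mu t-f_{k(t)}(t)$, so that $0\le g(t)\le\mu t$.

\begin{lm}\label{meanlm}
For all $t>0$, $g(t)\le Ct^\chi$.
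\end{lm}

{\it Proof.} Let $\Gamma(t)=\sup_{0<s\le t}g(s)/s^\chi$, which is finite.
Fix $\eta\in(0,1/4)$ with $\eta^\chi\le1/8$. Let $t\ge1$ be so large that
$\sqrt d\,h<\eta t$. Abbreviate $k=k(t)$, $\la=\la_k$ and
$t'=(1-2\eta)t$.

Tile the hyperplane $\{A=0\}$ by cubes $y+J$ of side $h$. Here $J$ is
centered at $0$, and $y$ runs over a copy of $h\ZZ^{d-1}$. Put
$$U(y)=\sup\{T_k(x,x'):\ x\in J,\ x'\in t'\one+y+J,\ x<x'\},$$
with $\sup\emptyset=-\infty$. Take a chain from $0$ to $Lt'\one$,
interpolate it linearly, and record the cube in which it meets each
hyperplane $\{A=it'\}$. The slabs between these hyperplanes are
independent. Hence
$Ee^{\la T_k(Lt')}\le(\sum_yEe^{\la U(y)})^L$. Letting $L\to\infty$ gives
\begin{equation}
\mu_kt'\le m_k(\la)t'\le\la^{-1}\log\sum_yEe^{\la U(y)}.
\label{cells}
\end{equation}

Fix $y$ with $U(y)>-\infty$. Choose an optimal pair $(x,x')$ as a function
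of the points in the slab $\{0<A<t'\}$. Put $a=-\eta t\one$ and
$b=(t'+\eta t)\one+y$. Then $a<x<x'<b$, and
$$T_k(a,b)\ge T_k(a,x)+U(y)+T_k(x',b).$$
The first and last terms on the right use points outside the slab. By
(\ref{curv}), $G(x-a)$ and $G(b-x')$ lie in $[\eta t-Ct^\chi,\eta t]$.
Also $f_k(s)\ge\mu s-g(s)$ for $s\le t$. So each of these two terms has
conditional mean, given the slab, at least
$$\mu\eta t-Ct^\chi-\eta^\chi\Gamma(t)t^\chi .$$

Next, $b-a=t\one+y$, so $t-G(b-a)\ge c|y|^2/t$ by (\ref{curv}).
Superadditivity and the bound $\Lambda_k(\la,s)\ge f_0(1)(s-1)$ give
$$\Lambda_k(\la,G(b-a))\le\Lambda_k(\la,t)-c|y|^2/t+C .$$
Combining these estimates by the conditional Jensen inequality,
$$\la^{-1}\log Ee^{\la U(y)}\le\Lambda_k(\la,t)-2\mu\eta t
+\tfrac14\Gamma(t)t^\chi+Ct^\chi-c|y|^2/t .$$

Since $\la h^2/t\ge\e/2$, the sum $\sum_ye^{-c\la|y|^2/t}$ is bounded by a
constant. Also $\la^{-1}\le Ct^\chi$. Thus (\ref{cells}) and (\ref{ab})
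imply
$$\mu t\le\Lambda_k(\la,t)+\tfrac14\Gamma(t)t^\chi+Ct^\chi .$$
By (\ref{cc}), $\Lambda_k(\la,t)\le f_k(t)+Ct^\chi+g(t)/4$. Therefore
$g(t)/t^\chi\le\Gamma(t)/3+C$. For bounded $t$ the same inequality follows
from $g(t)\le\mu t$. Taking suprema gives $\Gamma(t)\le\Gamma(t)/3+C$,
which proves the lemma. \qed

Let $t\ge1$, $k=k(t)$ and $\la=\la_k$. By (\ref{allsize}) and (\ref{ab}),
$$E(T_k(t)-\mu t)^+\le\la^{-1}Ee^{\la(T_k(t)-\mu t)}
\le\la^{-1}e^{C\la t^\chi}\le Ct^\chi .$$
Hence $E|T_k(t)-\mu t|=2E(T_k(t)-\mu t)^++g(t)\le Ct^\chi$. Since
$ET(t)\le\mu t$, we also have $E[T(t)-T_k(t)]\le g(t)$. This proves the
first bound in (\ref{upper3}). For $t<1$ these bounds are trivial. As
$T_{k(s)}\le T_{k(t)}\le T$ for $s\le t$, we obtain
\begin{equation}
E|T(s)-\mu s|+E|T_{k(t)}(s)-\mu s|\le Ct^\chi,\qquad0<s\le t .
\label{L1}
\end{equation}

Next we localize the optimal chains. Let $D\ge h$, and let $\theta>0$ be a
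small constant. Cover the set $\{z^\perp:z\in(0,t)^d,\ D\le|z^\perp|<2D\}$
by subsets of diameter at most $\theta D$. The number of subsets is bounded
in terms of $\theta$ and $d$. The set is empty unless $D\le\sqrt d\,t$.
Fix one subset $J$ and a point $y\in J$, and put $b=2t\one+y$.

Write $w_z$ for the weight of a Poisson point $z$. Let $\mathcal E$ be the
event that some Poisson point $z\in(0,t)^d$ with $z^\perp\in J$ satisfies
$$T(0,z)+w_z>\mu A(z)-\theta D^2/t .$$
On $\mathcal E$, take the point $z$ of this kind with the smallest $A(z)$.
Then $A(z)$ is a stopping time for the exploration of the points in order
of increasing $A$. Given the points explored so far, $T(z,b)$ has the law
of $T(G(b-z))$. For small $\theta$ we have $z<b$, and (\ref{curv}) gives
$$G(b-z)\ge2t-A(z)-C\theta^2D^2/t,\qquad G(b)\le2t-cD^2/t .$$
Also $T(0,b)\ge T(0,z)+w_z+T(z,b)$. If $\theta$ is fixed small enough, it
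follows that on $\mathcal E$,
$$|T(0,b)-\mu G(b)|+|T(z,b)-\mu G(b-z)|\ge c'D^2/t .$$
By (\ref{L1}) and Markov's inequality, $P(\mathcal E)\le Ch^2/D^2$.

By reflection, the same bound holds for the event $\mathcal E'$ that some
Poisson point $z\in(0,t)^d$ with $z^\perp\in J$ satisfies
$$w_z+T(z,t\one)>\mu(t-A(z))-\theta D^2/t .$$
Suppose neither event occurs, and an optimal chain contains a point $z$
with $z^\perp\in J$. Then $T(t)\le\mu t-2\theta D^2/t$, which again has
probability at most $Ch^2/D^2$. Sum over the subsets $J$ and over
$D=2^ish$, $i\ge0$. This proves the second bound in (\ref{upper3}).

It remains to prove (\ref{lower3}). Fix $s\ge1$. For large $t$ the region
$$R=\{z:\ t/3\le A(z)\le2t/3,\ \sqrt s\,h\le|z^\perp|\le2\sqrt s\,h\}$$
lies in $(0,t)^d$. Its volume is at least
$cs^{(d-1)/2}th^{d-1}=cs^{(d-1)/2}t^{\alpha\chi}$. Call a Poisson point
heavy if it lies in $R$ and its weight exceeds $Kst^\chi$, where $K\ge2$ is
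a constant. A heavy point exists with probability at least
$c_Ks^{-\alpha+(d-1)/2}$.

Let $T^-\le T(t)$ be the passage time after the heavy points are deleted.
Both $T^-$ and the passage times $T_k$, $k=k(t)$, are independent of the
heavy points. Condition on the heavy points, and suppose that $z$ is one of
them. By (\ref{curv}), $G(z)+G(t\one-z)\ge t-Cst^\chi$. So by (\ref{L1})
there is a constant $C_4$, independent of $K$ and $s$, such that with
conditional probability at least $1/2$ both
$$T^-\le\mu t+C_4t^\chi\qquad\mbox{and}\qquad
T_k(0,z)+T_k(z,t\one)\ge\mu t-C_4st^\chi .$$
Take $K=2C_4+2$. On this event
$T(t)\ge\mu t+(C_4+2)st^\chi>T^-$. Hence every optimal chain contains a
heavy point, and $\Delta(t)\ge\sqrt s\,h$. This proves (\ref{lower3}) and
Theorem \ref{thm3}. \qed

\end{document}
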